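\documentclass[reqno]{amsart}

\usepackage{amssymb,mathtools}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Lin}{\mc L_{\rm in}}
\newcommand{\Lout}{\mc L_{\rm out}}

\begin{document}
\title[Localization on graphs of finite bandwidth]{Anderson localization on graphs of finite bandwidth for arbitrary single-site distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a real symmetric band matrix on $\ell^2(\bb Z)$ with finitely many distinct entries, for instance the adjacency matrix of a quasi-one-dimensional graph, and let $V$ be an i.i.d.\ potential which is not deterministic. We prove that $A+V$ has, almost surely, an orthonormal basis of exponentially decaying eigenfunctions. We also prove exponential dynamical localization away from a closed countable set of energies, which is empty when the single-site distribution has infinite support. Bernoulli potentials are included. We assume neither periodicity of $A$, nor invertibility of the hopping matrices, nor the existence of moments.
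\end{abstract}
\maketitle

\section{Introduction}
We study the spectrum of the random operator
$$H=A+V$$
in $\ell^2(\bb Z)$, where $A$ is a real symmetric band matrix and the values $V(x)$ of the potential are independent with a common distribution $\mu$.
The main example is the Anderson model on a graph of finite bandwidth, i.e., a graph whose vertices can be labelled by distinct integers so that the labels of neighbors differ by a bounded amount.
All subgraphs of strips, all graphs with a free $\bb Z$-action and finite quotient, and all graphs of bounded degree which are quasi-isometric to a line or a half-line are of this kind.
One expects that any disorder localizes such a system at all energies.

When $\mu$ has a density there are classical results by Kunz and Souillard \cite{KS} for the line and by Goldsheid \cite{Go}, Lacroix \cite{La}, and Delyon, L\'evy, and Souillard \cite{DLS} for quasi-one-dimensional systems.
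Singular distributions are harder, since one cannot average over a single value of the potential.
In 1987 Carmona, Klein, and Martinelli \cite{CKM} treated them on the line.
In 1990 Klein, Lacroix, and Speis \cite{KLS} did so on the strip, relying on the work of Goldsheid and Margulis \cite{GM} on Lyapunov exponents.
Chapman and Stolz \cite{CS} and Macera and Sodin \cite{MS} reached more general block Jacobi matrices with i.i.d.\ blocks, provided that the off-diagonal blocks are invertible and certain irreducibility and moment conditions hold.
For scalar operators Rangamani \cite{Ra} allowed off-diagonal entries which come close to zero, and Gorodetski and Kleptsyn \cite{GK} removed stationarity.

All these results on singular distributions start from the transfer matrices of the operator.
On a general graph, even a periodic one, the off-diagonal blocks are singular and there are no such matrices.
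A solution of the eigenvalue equation may then have no continuation or many.
Eigenfunctions of finite support may occur with positive density, in which case the Wegner estimate needed for a multiscale analysis is false.
To our knowledge, localization for Bernoulli potentials has been open in this generality even for periodic graphs.

We settle the problem for all graphs of finite bandwidth and, more generally, whenever $A$ has finitely many distinct entries.
If $\mu$ is not a point mass, then $H$ has almost surely an orthonormal basis of exponentially decaying eigenfunctions.
Moreover, the eigenfunction correlator decays exponentially in expectation on every compact set of energies which avoids a certain closed countable set $\mc E$.
This set is empty if $\mu$ has infinite support.
The precise statement is Theorem \ref{T:main}.
For finitely supported $\mu$ we do not decide whether the correlator bound remains uniform near $\mc E$.

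Several ingredients of the proof have precedents.
Redolfi and Weikard \cite{RW} treat differential systems without unique continuation by working modulo compactly supported solutions and discarding the countably many parameters where a meromorphic matrix loses rank; we use discrete versions of both devices.
Lemma \ref{L:avoid} adapts Furstenberg's argument with subspaces of maximal mass \cite{Fu}.
Our gates play the role of the Schottky sets which Gou\"ezel \cite{Gou} inserts between arbitrary factors of a random product.
Comparing two independent intervals to control all energies at once is an idea found in von Dreifus and Klein \cite{DK}.

Section \ref{S:pre} locates bottlenecks through which the smallest possible number of channels pass.
In Section \ref{S:cell} we show that symplectic transfer matrices do exist between such bottlenecks, and in Section \ref{S:prod} we study their products.
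This leads to an estimate for Green's function in Section \ref{S:G}.
Section \ref{S:loc} contains a scale-invariant substitute for the Wegner estimate and the proof of localization.
An example follows in Section \ref{S:ex}.

Throughout, $c$ and $C$ are positive constants which may change from line to line.
We write ${}^\top$ for the transpose, ${}^*$ for the adjoint, and $1_S$ for the coordinate projection onto a set $S$.
The space $\bb C^{2r}$ carries the bilinear form $\omega((p,q),(\tilde p,\tilde q))=p^\top\tilde q-q^\top\tilde p$.
The annihilator of a subspace $S$ is $S^\omega$, and $S$ is a Lagrangian if $S=S^\omega$.
For two Lagrangians we put
$$\Delta(\mc L,\mc L')=\min\{\dist(X,\mc L'):X\in\mc L,\ |X|=1\}.$$
Since $\dist(X,\mc L')=\max\{|\omega(X,Y)|:Y\in\mc L',\ |Y|=1\}$, this is the least singular value of the pairing between $\mc L$ and $\mc L'$. In particular, $\Delta$ is symmetric.

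\section{Preliminaries}\label{S:pre}
The following assumption stands for the whole paper.
\begin{hyp}\label{H}
$A$ is a real symmetric matrix on $\bb Z\times\bb Z$ with finitely many distinct entries, and $A(x,y)=0$ for $|x-y|>W$.
The real random variables $V(x)$ are independent with a common distribution $\mu$ which is not a point mass.
\end{hyp}

We group the sites into \emph{layers} of $W$ consecutive integers, so that
$$(Hu)_n=T_{n-1}^\top u_{n-1}+(D_n+V_n)u_n+T_nu_{n+1},\qquad u_n\in\bb C^W.$$
Intervals are from now on finite intervals of layers, and $H_J$ is the restriction of $H$ to $J$.
The \emph{letters} $(D_n,T_n)$ come from a finite alphabet.
A sequence of letters is uniformly recurrent if each of its finite words occurs in it with bounded gaps.
We will use the standard fact that the orbit closure of any sequence under the shift contains a uniformly recurrent one.
The words of the latter are words of the original sequence.

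An interval $J=[a,b]$ together with a potential on it is called a \emph{collar} at the real energy $E$ if $H_J-E$ is invertible.
Its \emph{rank} is the rank $r$ of
$$t(E)=-T_{a-1}(H_J-E)^{-1}(a,b)T_b.$$
The equations $(H-E)u=0$ on a collar determine $u$ there from $u_{a-1}$ and $u_{b+1}$.
Eliminating these values adds real symmetric matrices to the diagonal blocks at $a-1$ and $b+1$ and couples the two layers by $t(E)$.
Write $t(E)=\alpha\beta^\top$ with real $W\times r$-matrices of rank $r$, and call
$$X=(p,q)=(\alpha^\top u_{a-1},\beta^\top u_{b+1})\in\bb C^{2r}$$
the \emph{data} of $u$ at the collar.
After the elimination the two sides interact only through the term $\alpha q$ in the equation at $a-1$ and the term $\beta p$ in the equation at $b+1$.

If $\supp\mu$ is infinite, let $\mc E_0=\emptyset$.
Otherwise let $\mc E_0$ be the set of those $E$ at which some collar with potential values in $\supp\mu$ has smaller rank than the rational matrix $t(\cdot)$.
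This set is countable.

We now fix $E_0\in\bb R$.
Until the end of the proof of Lemma \ref{L:barrier} we work at this energy, with a uniformly recurrent sequence from the orbit closure of our sequence of letters.
Each site $x$ will be given a two-element set $\mc V_x\subset\supp\mu$, and a \emph{pattern} is a potential with $V(x)\in\mc V_x$.
For any square matrix $M$ some pattern makes $M+V$ invertible, since $\det(M+V)$ is a non-zero polynomial of degree at most one in each $V(x)$.

\begin{lem}\label{L:frame}
There are a number $r$, a periodic choice of the sets $\mc V_x$, and a partition of $\bb Z$ into intervals of bounded length, alternately collars with prescribed patterns and \emph{cells} of at least two layers, with the following properties.
\begin{enumerate}
\item Each of these collars has rank $r$.
\item Let $J^*$ consist of a cell, its two collars, and one more layer on either side. Any pattern which makes $J^*$ a collar gives it rank at least $r$.
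\item If $E_0\notin\mc E_0$, the ranks in (1) are unchanged by small real changes of the energy. If $\supp\mu$ is infinite, the potential may be changed slightly as well.
\end{enumerate}
\end{lem}

\begin{proof}
If $\supp\mu$ is finite, use the same set $\mc V_x$ at all sites and let $r$ be the least rank of a collar whose potential is a pattern.
Choose well separated copies of a minimizing collar with bounded gaps.
Then (1) and (2) hold, and (3) follows from the definition of $\mc E_0$.

If $\supp\mu$ is infinite, let $r(J)$ be the largest rank of $J$ as a collar over all real potentials.
It is attained off the zero set of a non-zero polynomial.
Put $r=\min_Jr(J)$ and choose copies of a minimizing interval as before.
These intervals and the intervals $J^*$ carry only finitely many words.
Take a period for the $\mc V_x$ which exceeds their lengths.
Every pattern on each of these intervals $J$ makes it a collar of rank $r(J)$, provided that the elements of the $\mc V_x$ avoid the zeros of finitely many non-zero polynomials.
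This can be arranged within the infinite set $\supp\mu$.
Statement (3) holds since the maximal rank is stable and a change of energy is a change of potential.
\end{proof}

The type of a cell consists of the letters, the sets $\mc V_x$, and the collar patterns on the corresponding interval $J^*$.
There are finitely many types, and we use the same $\alpha$ and $\beta$ for equal collars.
Passing once more to the orbit closure, we assume that the sequence of types is uniformly recurrent.

\section{Solving the difference equation}\label{S:cell}
Let $F=[a,b]$ be a cell and let $\hat H_F$ be $H_F$ with the corrections resulting from the elimination of its two collars.
By a solution on $F$ we mean a triple $(u,p,q')$ satisfying
\begin{equation}\label{cell}
(\hat H_F-E_0)u+1_a\beta p+1_b\alpha'q'=0.
\end{equation}
Here and below primes refer to the right collar.
The data of the solution are $X=(p,\beta^\top u_a)$ and $X'=(\alpha'^\top u_b,q')$.
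For solutions belonging to patterns $V$ and $\tilde V$ the symmetry of $\hat H_F$ gives
\begin{equation}\label{green}
\omega(X',\tilde X')-\omega(X,\tilde X)=\sum_{x}(V(x)-\tilde V(x))u(x)\tilde u(x).
\end{equation}
Solutions with $X=X'=0$ extend to finitely supported eigenfunctions.
We call a pattern on $F$ \emph{admissible} if the only such solution is zero.
Admissible patterns exist, since $\hat H_F-E_0$ can be made invertible.

\begin{lem}\label{L:cell}
For an admissible pattern each $X\in\bb C^{2r}$ belongs to exactly one solution on $F$, and $X'=gX$ for a matrix $g\in\Sp(2r,\bb R)$.
\end{lem}

\begin{proof}
Choose the pattern on the two outer layers of $J^*$ so as to minimize $\dim\ker(H_{J^*}-E_0)$.
Suppose a null vector is non-zero at a site $x$ of these layers, and change $V(x)$.
By symmetry all new null vectors vanish at $x$, so they form a proper subspace of the old kernel.
This is impossible, and hence null vectors vanish on the outer layers.
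This gives $p=q'=0$, and the equations on those layers give $q=p'=0$.
By admissibility the kernel is trivial, i.e., $J^*$ is a collar.

After elimination the equation on the last layer of $J^*$ has the form $Mw+\beta'p'=0$ with symmetric $M$.
Its solutions $(w,p')$ form a space of dimension at least $r$.
The map $(w,p')\mapsto(p',\beta'^\top w)$ is injective on this space, since an element of its kernel extends to a null vector on $J^*$.
Its range $\mc L$ is isotropic and therefore a Lagrangian.

Suppose a solution on $F$ has $X=0$ and $X'\neq0$.
Then $X'\notin\mc L$, for otherwise the solution would extend to a null vector on $J^*$.
Let $f$ be supported on the first layer of $J^*$.
By \eqref{green} the data of $(H_{J^*}-E_0)^{-1}f$ at the right collar lie in $\{Y\in\mc L:\omega(X',Y)=0\}$, a space of dimension $r-1$.
These data determine the values on the last layer.
So $J^*$ has rank less than $r$, contradicting Lemma \ref{L:frame}.

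Thus a solution is determined by $X$.
As \eqref{cell} has $2r$ more unknowns than equations, every $X$ occurs.
By \eqref{green} the real matrix $g$ is symplectic.
\end{proof}

The lemma says that \eqref{cell} together with a prescribed value of $X$ is an invertible square system.
With a right-hand side $f$ in \eqref{cell} we therefore have
\begin{equation}\label{inh}
\|u\|\leq C(|X|+\|f\|),\qquad |X'-gX|\leq C\|f\|.
\end{equation}
Invertibility and these bounds persist under small perturbations of the coefficients.

Let $\Sigma(F)$ be the set of matrices $g$ arising from admissible patterns.
A \emph{transvection} with direction $v\neq0$ is a map $\tau X=X+\theta\omega(v,X)v$ with $\theta\neq0$.

\begin{lem}\label{L:transv}
For each $g\in\Sigma(F)$ there are transvections $\tau$ with $g\tau\in\Sigma(F)$ whose directions span $\bb R^{2r}$.
If $\mc L$ and $\mc L'$ are Lagrangians with $\mc L\cap\mc L'\neq0$, one of these transvections satisfies $\dim(\tau\mc L\cap\mc L')<\dim(\mc L\cap\mc L')$.
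\end{lem}

\begin{proof}
Fix a pattern giving $g$ and define $v_x$ by $u(x)=\omega(v_x,X)$.
If $u=0$, then \eqref{cell} gives $X=0$, so the $v_x$ span.
Suppose $v_x\neq0$ and change $V(x)$.
By \eqref{green} a solution of the new equation with zero data vanishes at $x$.
It then solves the old equation and is zero.
So the new pattern is admissible; denote its objects by tildes.
We have $\tilde v_x\neq0$, for otherwise the new solutions would make up all the old ones, forcing $v_x=0$.
By \eqref{green} the range of $g^{-1}\tilde g-1$ is thus the line through $v_x$.
A symplectic matrix with this property is a transvection with direction $v_x$.

For the second claim pick $0\neq X_0\in\mc L\cap\mc L'$ and a direction $v$ with $\omega(v,X_0)\neq0$.
If $X\in\mc L$ and $\tau X\in\mc L'$, pairing with $X_0$ gives $\omega(v,X)=0$.
Hence $\tau\mc L\cap\mc L'=\mc L\cap\mc L'\cap v^\omega$.
\end{proof}

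In particular, for any two Lagrangians some $g\in\Sigma(F)$ satisfies $g\mc L\cap\mc L'=0$.
By compactness there is a $\delta_0>0$ such that
\begin{equation}\label{d0}
\max_{g\in\Sigma(F)}\Delta(g\mc L,\mc L')\geq\delta_0
\end{equation}
for all cells and all Lagrangians.

\section{Products of transfer matrices}\label{S:prod}
A \emph{product} is a matrix $g_n\cdots g_1$ with $g_j\in\Sigma(F_j)$ for consecutive cells $F_1,\dots,F_n$.
In a \emph{random product} the admissible patterns are chosen independently and uniformly.
In the next two lemmas we assume $r\geq1$.

\begin{lem}\label{L:avoid}
For every $\varepsilon>0$ there are $n_0\geq1$ and $\delta\in(0,1)$ such that a random product $g$ over any $n_0$ consecutive cells satisfies
$$\bb P\big(\Delta(g^{\pm1}\mc L,\mc L')<2\delta\big)\leq\varepsilon$$
for either sign and all Lagrangians $\mc L$ and $\mc L'$.
\end{lem}

\begin{proof}
It suffices to find $n_0$ with $\bb P(g\mc L\cap\mc L'\neq0)\leq\varepsilon$ in all cases.
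The number $\delta$ then exists by compactness, as there are finitely many products of length $n_0$.

Let $[\mc L]\in\Lambda^r\bb C^{2r}$ be the exterior product of a basis of $\mc L$.
Let $\mc Y$ be the family of all subspaces contained in a hyperplane $\{\xi:\xi\wedge[\mc L']=0\}$ for some Lagrangian $\mc L'$.
Define $\pi_k(n)$ as the supremum of $\bb P(g[\mc L]\in Y)$ over all runs of $n$ cells, all $\mc L$, and all $Y\in\mc Y$ with $\dim Y\leq k$.
Conditioning on the last factor shows that $\pi_k$ is non-increasing.
We must prove that it tends to $0$ for every $k$.

Otherwise let $k\geq1$ be the least index with a limit $\pi>0$, and fix an integer $N>2/\pi$.
Given a small $\epsilon>0$, choose $n$ with $\pi_k(n)<\pi+\epsilon$ and $\pi_{k-1}(n)<\epsilon$.
Then choose a run of $n+N$ cells, $\mc L$, and $Y$ for which the probability exceeds $\pi-\epsilon$.
For $0\leq j\leq N$ let $\mc S_j$ be the set of preimages of $Y$ under the products over the last $j$ cells.

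Consider the probabilities that the first $n+N-j$ factors send $[\mc L]$ into the various members of $\mc S_j$.
Each is at most $\pi+\epsilon$.
A weighted average of them exceeds $\pi-\epsilon$, with weights bounded below independently of $\epsilon$.
So each is at least $3\pi/4$ when $\epsilon$ is small.
Two distinct members intersect in dimension less than $k$, so the corresponding events overlap with probability less than $\epsilon$.
It follows that $|\mc S_j|<N$ for small $\epsilon$.

Now $\mc S_{j+1}=\bigcup_{g\in\Sigma(F)}g^{-1}\mc S_j$ for the appropriate cell $F$, and so $|\mc S_j|$ is non-decreasing.
For some $j$ we have $|\mc S_{j+1}|=|\mc S_j|$ and hence $g^{-1}\mc S_j=\mc S_{j+1}$ for all $g\in\Sigma(F)$.
The transvections of Lemma \ref{L:transv} therefore permute the finite set $\mc S_{j+1}$.
Being unipotent, they fix each member $Y'$.
Such a $Y'$ lies in the hyperplane of a Lagrangian $\mc L_2$ and, being hit with positive probability, contains some $[\mc L_1]$.
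By Lemma \ref{L:transv} finitely many of these transvections move $\mc L_1$ to a complement of $\mc L_2$.
This contradicts the invariance of $Y'$.
\end{proof}

Every $g\in\Sp(2r,\bb R)$ can be written as $O_1\diag(S_g,S_g^{-1})O_2$ with orthogonal symplectic $O_1,O_2$ and $S_g=\diag(s_1(g),\dots,s_r(g))$, where $s_1\geq\dots\geq s_r\geq1$.
Fix such a factorization and put $\Lin(g)=O_2^{-1}(0\oplus\bb C^r)$ and $\Lout(g)=O_1(\bb C^r\oplus0)$.
Suppose $\Delta(\sigma\Lout(g),\Lin(h))\geq\delta_0$ for some $\sigma\in\Sigma(F)$.
Up to orthogonal factors, $h\sigma g$ then has a block $S_hMS_g$ with $\|M^{-1}\|\leq\|\sigma^{-1}\|/\delta_0$.
Hence, with $c$ independent of $g$ and $h$,
\begin{equation}\label{sv}
s_j(h\sigma g)\geq c\max\{s_j(h),s_j(g)\},\qquad \prod_{j=1}^rs_j(h\sigma g)\geq c\prod_{j=1}^rs_j(h)s_j(g).
\end{equation}

\begin{lem}\label{L:barrier}
There are products $h$ for which $s_r(h)$ is arbitrarily large.
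\end{lem}

\begin{proof}
Otherwise let $k\in\{0,\dots,r-1\}$ be the least index such that $s_{k+1}\leq B$ for all products and some $B$.
If $k\geq1$, then $s_k$ is unbounded.
By uniform recurrence, \eqref{d0}, and \eqref{sv}, every sufficiently long run of cells then carries a product with $s_k$ as large as we please.

Fix $n$.
Take a sequence of $n$-tuples of products $h_1,\dots,h_n$ over consecutive runs separated by single cells, such that all $s_k(h_j)$ tend to infinity.
If $k=0$, use empty runs and $h_j=1$.
Choose $\sigma_j$ in the $j$-th separating cell with $\Delta(\sigma_j\Lout(h_j),\Lin(h_{j+1}))\geq\delta_0$.
Along a subsequence the types of these cells and the $\sigma_j$ are constant, while the orthogonal factors and the singular values $s_{k+1},\dots,s_r$ of each $h_j$ converge.
The constants below do not depend on $n$.

For $h=h_j$ let $e_l,f_l$ and $e_l',f_l'$ be the limits of the images of the standard symplectic basis under $O_2^{-1}$ and $O_1$, respectively.
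Let $N_j$ be the real span of $f_1,\dots,f_k$ and $P_j$ that of $e_1',\dots,e_k'$.
The rules $e_l\mapsto s_le_l'$ and $f_l\mapsto s_l^{-1}f_l'$ for $l>k$ define a symplectic map $\bar h_j:N_j^\omega/N_j\to P_j^\omega/P_j$.
After division by $s_1\cdots s_k$ the matrices $\Lambda^kh_j$ and $\Lambda^{k+1}h_j$ have limits $h_j^{(k)}$ and $h_j^{(k+1)}$.
Inspection of basis vectors gives
$$h_j^{(k)}\xi=\langle\xi,e_1\wedge\dots\wedge e_k\rangle\,e_1'\wedge\dots\wedge e_k',\qquad
h_j^{(k+1)}(\xi\wedge X)=h_j^{(k)}\xi\wedge\bar h_jX$$
for $X\in N_j^\omega$.

Call a symplectic matrix $\rho_j$ \emph{regular} if $\rho_jP_j\cap N_{j+1}^\omega=0$ or, equivalently, if $h_{j+1}^{(k)}(\Lambda^k\rho_j)h_j^{(k)}\neq0$.
Each class in $P_j^\omega/P_j$ then has a unique representative $X$ with $\rho_jX\in N_{j+1}^\omega$.
This defines a symplectic map $\bar\rho_j$ onto $N_{j+1}^\omega/N_{j+1}$.
For $i\leq j$ and $l\in\{k,k+1\}$ set
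$M_l=h_j^{(l)}(\Lambda^l\rho_{j-1})\cdots(\Lambda^l\rho_i)h_i^{(l)}$.
If all the $\rho$'s are regular, the formulas above imply
\begin{equation}\label{low}
\|M_{k+1}\|\geq\|M_k\|\,\|\bar h_j\bar\rho_{j-1}\cdots\bar\rho_i\bar h_i\|.
\end{equation}
If all the $\rho$'s belong to the sets $\Sigma$ of their cells, the bound $s_{k+1}\leq B$ implies
\begin{equation}\label{up}
\|M_{k+1}\|\leq B\|M_k\|.
\end{equation}

The second inequality in \eqref{sv} and the bound $s_{k+1}\leq B$ show that $\|h_{j+1}^{(k)}(\Lambda^k\sigma_j)h_j^{(k)}\|\geq c$.
This norm is the absolute value of the determinant of the pairing between $\sigma_jP_j$ and $N_{j+1}$ in the bases just described.
So $\sigma_j$ is regular and, with $P=P_j$, $N=\sigma_j^{-1}N_{j+1}$, and $S=(P+N)^\omega$, the decomposition $\bb R^{2r}=P\oplus N\oplus S$ has projections bounded by $C$.
By Lemma \ref{L:transv} there is a transvection $\tau$, with $\sigma_j\tau$ in the set $\Sigma$ of the cell, whose direction $v=v_P+v_N+v_S$ satisfies $|v_S|\geq c$.
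Here $v$ and the parameter $\theta_0$ of $\tau$ come from a fixed finite set.

Let $\tau_\theta$ have direction $v$ and parameter $\theta$, and identify $P^\omega/P$ with $S$.
Given $X\in S$, solve $\tau_\theta(X+Y)\in N\oplus S$ for $Y\in P$.
One finds that $\sigma_j\tau_\theta$ is regular exactly when $1+\theta\omega(v_N,v_P)\neq0$, and that it then induces $\bar\sigma_j\bar\tau_\theta$, where
$$\bar\tau_\theta X=X+\frac{\theta}{1+\theta\omega(v_N,v_P)}\,\omega(v_S,X)v_S.$$
We claim that the denominator does not vanish at $\theta_0$.
The matrices $M_l(\theta)=h_{j+1}^{(l)}\Lambda^l(\sigma_j\tau_\theta)h_j^{(l)}$ are affine in $\theta$.
If the claim failed, $M_k$ would have a simple zero and $\bar\tau_\theta$ a pole at $\theta_0$.
Then \eqref{low} would give $M_{k+1}(\theta_0)\neq0$, contradicting \eqref{up}.
We have thus found, for each $j$, a transvection $\bar\tau_j$ of $P_j^\omega/P_j$ with $\|\bar\tau_j-1\|\geq c$.

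Let $\Omega_1$ be the image of the unit ball under $\bar h_1$, and put
$\Omega_{j+1}=\bar h_{j+1}\bar\sigma_j(\Omega_j\cup\bar\tau_j\Omega_j)$.
By \eqref{low} and \eqref{up} all these sets lie in balls of radius $B$.
Symplectic maps preserve volume, so $\vol\Omega_j\geq\vol\Omega_1$.
The set $\Omega_j\cap\bar\tau_j^m\Omega_j$ lies in a slab of width $C/m$.
For some $m$ independent of $j$ and $n$ its volume is therefore at most $\frac12\vol\Omega_1$.
It follows that
$$\vol\Omega_{j+1}-\vol\Omega_j=\vol(\bar\tau_j\Omega_j\setminus\Omega_j)\geq\frac1m\vol(\bar\tau_j^m\Omega_j\setminus\Omega_j)\geq\frac{\vol\Omega_1}{2m}.$$
For large $n$ this contradicts the boundedness of the $\Omega_j$.
\end{proof}

We now assemble these pieces.
Take $n_0$ and $\delta$ from Lemma \ref{L:avoid} with $\varepsilon=2^{-30}$.
Choose $C_0\geq1$ so that every solution on a cell with an admissible pattern satisfies
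$(1+\max_n\|T_n\|)\|u\|\leq C_0\min\{|X|,|X'|\}$, and put $B=16C_0/\delta^2$.
A \emph{gate} consists of $n_0$ entrance cells, a run of cells with fixed patterns whose product $h$ satisfies $s_r(h)\geq B$, and $n_0$ exit cells, together with all adjacent collars.
The middle run is its \emph{barrier}, and we abbreviate $\Lin=\Lin(h)$ and $\Lout=\Lout(h)$.
Note that
$$|hX|\geq B\dist(X,\Lin),\qquad\dist(hX,\Lout)\leq|X|/B,$$
and that the same holds for $h^{-1}$ with $\Lin$ and $\Lout$ exchanged.
If $r=0$, each of the three runs is a single cell. All data are then zero, and conditions involving $\Delta$ are considered to be satisfied.

We will perturb a gate as follows.
On its collars $E_0$ is replaced by a nearby real number $E$, with $E=E_0$ if $E_0\in\mc E_0$.
On its cells $E_0$ is replaced by $E+i\eta$ with small $\eta>0$.
If $\supp\mu$ is infinite, we also allow the potential to differ slightly from the pattern.
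By Lemma \ref{L:frame}(3) the matrices $\alpha$ and $\beta$ may be chosen continuously.
For sufficiently small perturbations \eqref{inh} remains true, and so do the following statements about the perturbed matrices.
\begin{itemize}
\item[(G1)] For any Lagrangian $\mc L$, all but a fraction $\varepsilon$ of the admissible entrance patterns give a product $g$ with $\Delta(g\mc L,\Lin)\geq\delta$, whatever the perturbation.
\item[(G2)] If $\Delta(\mc L,\Lin)\geq\delta$ and $X\in\mc L$, then $|hX|\geq\frac12\delta B|X|$ and $\dist(hX,\Lout)\leq\frac14\delta|hX|$.
\item[(G3)] Solutions on a cell satisfy $(1+\max_n\|T_n\|)\|u\|\leq2C_0\min\{|X|,|X'|\}$.
\end{itemize}
The mirror images of (G1) and (G2) hold too.

We return to the sequence of letters of $A$ itself.
A \emph{gate word} is a word which underlies a gate in some uniformly recurrent sequence of its orbit closure.
For each gate word we fix one such gate.

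\begin{lem}\label{L:dense}
There is an $\ell$ such that any $\ell$ consecutive letters of $A$ contain a gate word.
\end{lem}

\begin{proof}
Otherwise some sequence in the orbit closure contains no gate word.
Neither does a uniformly recurrent sequence in its own orbit closure, contrary to the construction above.
\end{proof}

Only finitely many gates are therefore needed, and a common size of the perturbation serves for all of them.
This gives a number $\eta_0>0$ and a set $\mc U$ of permissible $E$.
The set $\mc U$ is a bounded open interval about $E_0$ if $E_0\notin\mc E_0$, and $\mc U=\{E_0\}$ otherwise.

\section{Green's function}\label{S:G}
For a function $\psi$ and an interval $J=[a,b]$ we write $\|\psi\|_J=\|1_J\psi\|$ and
$$|\psi|_z=(|\psi_z|^2+|\psi_{z+1}|^2)^{1/2},\qquad|\psi|_{\partial J}=|\psi|_{a-1}+|\psi|_b.$$
Constants may now depend on $A$, $\mu$, and $E_0$, but not on the position of an interval.
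The estimates in this section and Theorem \ref{T:two} also hold, with uniform constants, if two of the $T_n$ are replaced by zero, since this destroys at most two of the gates used.

\begin{thm}\label{T:fixed}
Suppose $\zeta=E+i\eta$ with $E\in\mc U$ and $0<\eta\leq\eta_0$.
Let $I\subset J$ be intervals with $|I|=L$.
Outside an event of probability at most $Ce^{-cL}$, which is independent of the potential off $J$, we have
\begin{equation}\label{fixed}
\min_{z\in I}|\psi|_z\leq Ce^{-cL}|\psi|_{\partial J}+C\,\frac{|\zeta-E'|}{\sqrt\eta}\,\|\psi\|_J
\end{equation}
for all real $E'$ and all solutions of $H\psi=E'\psi$.
\end{thm}

\begin{proof}
We may assume that $L$ is large.
Select at least $cL$ gate words in $I$, separated from each other and from the ends of $I$.
On each of them define a distribution $\nu$ of potentials as follows.
Use the prescribed patterns on the collars and the barrier, and independent uniform admissible patterns on the entrance and exit cells.
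If $\supp\mu$ is infinite, replace each value independently by a sample of $\mu$ conditioned on a small neighborhood of that value.
The distribution of $V$ on the gate dominates a positive multiple of $\nu$.
After enlarging the probability space we may thus assume that each gate is, independently and with probability at least $c$, \emph{active}, in which case its potential has distribution $\nu$.
Except with probability $Ce^{-cL}$, the number $n$ of active gates is at least $cL$.
We condition on the set of active gates.

Let $J=[a,b]$, let $\Gamma$ be the union of the collars of the active gates, and put
$$K=H_J-E-i\eta1_{J\setminus\Gamma}-i1_a-i1_b.$$
Eliminating the collars in $\Gamma$ gives a complex symmetric matrix $\hat K$ on $J\setminus\Gamma$ with imaginary part $-\eta-1_a-1_b$.
All its principal submatrices are invertible.
In particular, Green's function $G=K^{-1}$ exists.

At a collar in $\Gamma$ let $\mc L^-$ be the space of data of solutions of all equations of $\hat K$ to the left of the collar.
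It is the graph of a complex symmetric matrix and hence a Lagrangian.
For a layer $z\notin\Gamma$ to the right of the collar, let $\hat K_z$ be the part of $\hat K$ from the collar up to $z$, with $-i1_z$ added if $z<b$.
The solutions of $\hat K_z\varphi+\beta p=0$ define in the same way a Lagrangian $\mc L^+(z)$.

Call an active gate \emph{left aligned} if $\Delta(\mc L^-,\Lin)\geq\delta$ at the first collar of its barrier.
Call it \emph{aligned with $z$} if $\Delta(\mc L^+(z),\Lout)\geq\delta$ at the last collar of its barrier, and \emph{right aligned} if it is aligned with $b$.
By (G1) the first property fails with probability at most $\varepsilon$, given everything to the left of the entrance cells.
Likewise the second fails with probability at most $\varepsilon$, given everything to the right of the exit cells.

Let $u=Gf$ with $f$ supported on the layer $b$.
Its data at each collar lie in $\mc L^-$.
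Put $w_b=f$ and $w_z=-T_zu_{z+1}-iu_z$ when $z$ and $z+1$ lie in one cell.
For the $j$-th active gate fix layers $z_j$ and $z_j+1$ in its last entrance cell.
We claim that
\begin{equation}\label{half}
|w_{z_j}|\leq2C_0|X|\leq\tfrac12|w_z|
\end{equation}
if this gate is left aligned and aligned with $z$.
Here $X$ denotes the data of $u$ at the first collar of the barrier.

To see this, let $\varphi$ be a solution with data $Y\in\mc L^+(z)$ at the last collar of the barrier.
Taking imaginary parts in $\varphi^*(\hat K_z\varphi+\beta p)=0$ gives $|\varphi_z|\leq|Y|$.
The function $u$ solves the corresponding equation with right-hand side $1_zw_z$, and so $\omega(hX,Y)=\varphi_z^\top w_z$.
Therefore $\dist(hX,\mc L^+(z))\leq|w_z|$.
On the other hand, (G2) and the two alignments give
$$\dist(hX,\mc L^+(z))\geq\tfrac12\delta|hX|\geq\tfrac14\delta^2B|X|=4C_0|X|.$$
Together with (G3) this proves \eqref{half}.
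No bound on the operator between the gates has been used.

Given a set $\mc J$ of active gates, inspect its members from right to left, starting with the target $z=b$.
If gate $j$ is aligned with the current target, declare a success and make $z_j$ the new target.
Otherwise declare a failure and keep the target.
For fixed $\mc J$ the current target depends only on the potential to the right of the gate under inspection.
The probability of at least $n/10$ failures is thus at most $2^n\varepsilon^{n/10}=4^{-n}$.
So, except with probability $2^{-n}$, there are fewer than $n/10$ failures for every $\mc J$.
Similarly, except with probability $4^{-n}$, at least $9n/10$ gates are left aligned.
Taking these for $\mc J$ we get at least $4n/5$ successes, to each of which \eqref{half} applies.

The mirror argument for sources on the layer $a$ gives at least $4n/5$ successes among the right aligned gates.
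At least $3n/5$ gates are successes in both procedures.
Choose a median one among these, say gate $j$, and let $\chi$ be the projection onto the layers $z_j$ and $z_j+1$.
There are at least $3n/10-1$ successes on either side of it.
Iterating \eqref{half} and its mirror image, and using that the transfer matrices within one gate are bounded, we find
\begin{equation}\label{off}
\|\chi G1_a\|+\|\chi G1_b\|\leq Ce^{-cL}.
\end{equation}

Next let $u=Gf$ with $f=\chi f$, and let $X$ and $X'$ be the data of $u$ on the two sides of the cell containing $z_j$.
At the first collar of the barrier we have $gX\in\mc L^-$ and $X'\in\mc L^+(b)$.
Right alignment gives $\dist(X',\Lin)\leq\frac14\delta|X'|$, and left alignment then gives $\dist(X',\mc L^-)\geq\frac12\delta|X'|$.
Now \eqref{inh} yields $|X|+|X'|\leq C\|f\|$ and $\|\chi u\|\leq C\|f\|$.
Taking imaginary parts in $u^*Ku=u^*f$ we obtain $\eta\|u\|^2_{J\setminus\Gamma}\leq C\|f\|^2$.
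The values of $u$ on a collar are bounded by a multiple of those on the two neighboring layers.
Since $G$ is symmetric, we conclude that
\begin{equation}\label{ward}
\|\chi G\|=\|G\chi\|\leq C\eta^{-1/2}.
\end{equation}

Finally, if $H\psi=E'\psi$, then $K1_J\psi=(E'-E-i\eta1_{J\setminus\Gamma})1_J\psi+f$, where $f$ is supported on the layers $a$ and $b$ and $\|f\|\leq C|\psi|_{\partial J}$.
Applying $\chi G$ and using \eqref{off} and \eqref{ward} gives \eqref{fixed}.
\end{proof}

\begin{cor}\label{C:real}
Let $E\in\mc U$ and let $I\subset J$ be intervals with $|I|=L$.
Outside an event of probability at most $Ce^{-cL}$, independent of the potential off $J$, all solutions of $H\psi=E\psi$ satisfy
$\min_{z\in I}|\psi|_z\leq Ce^{-cL}|\psi|_{\partial J}$.
\end{cor}

\begin{proof}
By Fatou's lemma, with probability at least $1-Ce^{-cL}$, inequality \eqref{fixed} holds for infinitely many of the values $\eta=1/k$.
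Put $E'=E$ and let $k\to\infty$.
\end{proof}

\section{Localization}\label{S:loc}
The next theorem replaces the Wegner estimate.
It allows two intervals to have a common eigenvalue, since it measures a resonance against the strength with which it is coupled to its surroundings.

\begin{thm}\label{T:two}
Suppose $E_0\notin\mc E_0$, and let $\mc U'$ be an open interval about $E_0$ whose closure lies in $\mc U$.
Let $J_1$ and $J_2$ be disjoint intervals with $2\leq|J_2|\leq R$, and let $I\subset J_1$ have length $L$.
With probability at least $1-CRe^{-cL}$ we have
\begin{equation}\label{two}
\min_{z\in I}|\psi|_z\leq CRe^{-cL}\Big(|\psi|_{\partial J_1}+\frac{|\psi|_{\partial J_2}}{\|\psi\|_{J_2}}\,\|\psi\|_{J_1}\Big)
\end{equation}
for all $E'\in\mc U'$ and all solutions of $H\psi=E'\psi$ with $\|\psi\|_{J_2}\neq0$.
\end{thm}

\begin{proof}
We may assume that $L$ is large.
Condition on the potential in $J_2$.
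Let $\Pi$ be the projection onto the two end layers of $J_2$, and put $K_2=H_{J_2}-i\Pi$.
Let $Z$ consist of the point $i$ and the complex conjugates of the non-real eigenvalues of $K_2$, repeated according to multiplicity.
For $\Im\zeta>0$ put $P(\zeta,E')=\Im\zeta/|\zeta-E'|^2$.

For every such $\zeta$ and every integer $Q\geq2$ there are $Q$ points $\zeta'$ in the upper half plane such that
\begin{equation}\label{net}
\max_{\zeta'}P(\zeta',E')\geq\frac{Q}{18}P(\zeta,E')\qquad\text{for all }E'\in\bb R.
\end{equation}
Indeed, map the half plane conformally onto the unit disk, sending $\zeta$, $\zeta'$, and $E'$ to $0$, $w$, and $e^{i\phi}$.
The quotient $P(\zeta',E')/P(\zeta,E')$ becomes $(1-|w|^2)/|e^{i\phi}-w|^2$, and the points $w=(1-1/Q)e^{2\pi ij/Q}$ have the required property.

Take $Q=\lceil e^{c_0L/2}\rceil$, where $c_0$ is the exponent in Theorem \ref{T:fixed}.
Apply that theorem with $J=J_1$ at all permissible points $\zeta'$ which arise in this way from $Z$.
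Apply Corollary \ref{C:real} at all real eigenvalues of $K_2$ in $\mc U$.
The total exceptional probability is at most $CRQe^{-c_0L}$.

If $E'$ is an eigenvalue of $K_2$, the corollary gives \eqref{two}.
Otherwise put $G_2=(K_2-E')^{-1}$ and $\kappa=|\psi|_{\partial J_2}/\|\psi\|_{J_2}$.
We have $1_{J_2}\psi=G_2\Pi f$ with $\|f\|\leq C|\psi|_{\partial J_2}$; in particular, $\kappa>0$.
Since $G_2-G_2^*=2iG_2\Pi G_2^*$,
$$c\kappa^{-2}\leq\tr(G_2\Pi G_2^*)=\Im\tr G_2\leq\sum_{\zeta\in Z}P(\zeta,E').$$
We also have $P(i,E')\geq c$.
By \eqref{net} one of our points therefore satisfies
$$P(\zeta',E')\geq cQ\max\{1,(R\kappa^2)^{-1}\}.$$
It is permissible for large $L$, because $|\zeta'-E'|\leq1/P(\zeta',E')\leq C/Q$.
At this point the coefficient of $\|\psi\|_{J_1}$ in \eqref{fixed} is $CP(\zeta',E')^{-1/2}\leq C(R/Q)^{1/2}\kappa$.
This proves \eqref{two}.
\end{proof}

We denote by $P_E$ the orthogonal projection onto $\ker(H-E)$ and by $\delta_x$ the unit vector at the site $x$.
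If $\psi=P_E\delta_x$ and $|\psi|_z=0$, then
\begin{equation}\label{cut}
\text{$\psi$ vanishes on any side of the layers $z,z+1$ which does not contain $x$.}
\end{equation}
Indeed, the part $\tilde\psi$ of $\psi$ on such a side lies in $\ker(H-E)$, and hence $\|\tilde\psi\|^2=\langle\tilde\psi,\psi\rangle=\langle\tilde\psi,\delta_x\rangle=0$.

\begin{thm}\label{T:main}
Under Hypothesis \ref{H} the following statements hold.
\begin{enumerate}
\item There is a closed countable set $\mc E\subset\bb R$, empty if $\supp\mu$ is infinite, such that for every compact $\mc K\subset\bb R\setminus\mc E$ there are $C,c>0$ with
$$\bb E\sup_{|f|\leq1}\big|\langle\delta_x,f(H)1_{\mc K}(H)\delta_y\rangle\big|\leq Ce^{-c|x-y|}$$
for all $x,y\in\bb Z$. The supremum is taken over Borel functions.
\item For each fixed $E\in\bb R$, almost surely, all the functions $P_E\delta_x$ have finite support.
\item Almost surely $\ell^2(\bb Z)$ has an orthonormal basis of exponentially decaying eigenfunctions of $H$.
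\end{enumerate}
\end{thm}

\begin{proof}
Given a function $\psi$, let $z_+(R)$ and $z_-(R)$ minimize $|\psi|_z$ over $[R,2R]$ and $[-2R,-R]$, respectively, and let $\rho(R)$ be the larger of the two minima.

For (1) fix $E_0\notin\mc E_0$ and $\mc U'$ as in Theorem \ref{T:two}.
Number the layers so that $x$ lies in layer $0$ and $y$ in layer $L$.
We may assume that $L$ is large and positive.
We first replace $T_{-N-1}$ and $T_N$ by zero for some $N>L$.
By Theorem \ref{T:two} and a union bound there are a $\gamma>0$ and an event of probability at least $1-Ce^{-cL}$ with the following property.
For every $R=2^kL$, $k\geq0$, all disjoint intervals $J_1,J_2\subset[-4R,4R]$ of at least two layers, and all $I\subset J_1$ with $|I|\geq R/4$, inequality \eqref{two} holds with the prefactor $e^{-3\gamma R}$.
We work on this event.

Let $\|\psi\|_*^2=\sum_n|\psi_n|^2/(1+n^2)$.
Suppose $E\in\mc U'$, and let $\psi$ be a multiple of $P_E\delta_x$ with $\|\psi\|_*=1$.
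We claim that
\begin{equation}\label{claim}
\min\{|\psi_0|,|\psi_L|\}\leq e^{-\gamma L}.
\end{equation}
Assume the contrary.
Let $m$ be the minimum of $|\psi|_z$ over $1\leq z\leq L-2$, attained at $z_0$.
The disjoint intervals
$$J^-=[z_-(2R)+1,z_0],\qquad J^+=[z_0+1,z_+(2R)]$$
contain $0$ and $L$, respectively.
They satisfy $e^{-\gamma L}\leq\|\psi\|_{J^\pm}\leq5R$ and $|\psi|_{\partial J^\pm}\leq m+\rho(2R)$.
Use them as $J_1$ and $J_2$ in either order.
For every interval $I$ of length at least $R/4$ contained in one of them we get
\begin{equation}\label{rec}
\min_{z\in I}|\psi|_z\leq e^{-3\gamma R}(1+5Re^{\gamma L})(m+\rho(2R))\leq\tfrac14(m+\rho(2R)).
\end{equation}
In particular, $\rho(R)\leq\frac14(m+\rho(2R))$.
As $\psi$ is supported in $[-N,N]$, downward induction gives $\rho(R)\leq m$ for all our values of $R$.
Now take $R=L$ in \eqref{rec}, and let $I$ be the longer of $[1,z_0]$ and $[z_0+1,L-2]$.
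The result is $m\leq m/2$, so $m=0$.
But then \eqref{cut} gives $\psi_L=0$.
This contradiction proves \eqref{claim}.

The normalizations $\varphi_E$ of the non-zero vectors $P_E\delta_x$ are orthonormal, and $|\langle\delta_x,P_E\delta_y\rangle|=|\varphi_E(x)\varphi_E(y)|$.
By \eqref{claim} and Bessel's inequality,
$$\sum_{E\in\mc U'}|\langle\delta_x,P_E\delta_y\rangle|\leq(1+L)e^{-\gamma L}\sum_E\|\varphi_E\|_*^2\leq C(1+L)e^{-\gamma L}.$$
Off our event the sum on the left is at most $1$.
Its expectation is thus at most $Ce^{-cL}$, uniformly in $N$.
This sum is the total variation on $\mc U'$ of the spectral measure associated with $\delta_x$ and $\delta_y$.
As $N\to\infty$ the truncated operators converge to $H$ in the strong resolvent sense, so the spectral measures converge weakly.
The total variation on an open set is lower semicontinuous under weak convergence.
Fatou's lemma now gives the same bound for $H$.

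Let $\mc E$ be the complement of the union of the intervals $\mc U'$ over all $E_0\notin\mc E_0$.
It is a closed subset of $\mc E_0$, and (1) follows by covering $\mc K$ with finitely many of these intervals.

For (2) use Corollary \ref{C:real} with $E_0=E$, a union bound over the intervals in $[-4R,4R]$, and the Borel--Cantelli lemma.
Taking $J=[z_-(2R)+1,z_+(2R)]$ we find that, almost surely, every solution of $H\psi=E\psi$ satisfies $\rho(R)\leq\frac12\rho(2R)$ for all large $R$.
If $\psi$ is bounded, this forces $\rho(R)=0$ for all large $R$.
Now apply \eqref{cut}.

For (3) exhaust $\bb R\setminus\mc E$ by countably many compact sets $\mc K$.
By (1), almost surely, for each such $\mc K$ and each $x$, the functions $f(H)1_{\mc K}(H)\delta_x$ decay exponentially, uniformly in $|f|\leq1$.
In particular, the orbit of $1_{\mc K}(H)\delta_x$ under $e^{-itH}$ is precompact.
By the RAGE theorem (see \cite{AW}) a vector with precompact orbit lies in the closed span of the eigenfunctions.
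The countable set $\mc E$ cannot carry continuous spectrum either, so $H$ has pure point spectrum.
Each eigenspace is the closed span of the functions $P_E\delta_x$.
These decay exponentially if $E\notin\mc E$ and, by (2), have finite support if $E\in\mc E$.
The Gram--Schmidt process in each eigenspace produces the desired basis.
\end{proof}

\begin{cor}
The conclusions of Theorem \ref{T:main} hold when $A$ is the adjacency matrix or the Laplacian of any graph of finite bandwidth.
\end{cor}

\begin{proof}
Label the vertices by integers and add the unused integers as isolated vertices.
The resulting matrix satisfies Hypothesis \ref{H}, and the operator on the graph is a direct summand of $H$.
\end{proof}

\section{Example}\label{S:ex}
The diamond chain has vertices $o_k$, $x_k$, and $y_k$ for $k\in\bb Z$, with both $x_k$ and $y_k$ adjacent to $o_k$ and $o_{k+1}$.
Let $A$ be its adjacency matrix, and let $V$ take the values $0$ and $1$ with equal probability.
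With the layers $(o_k,x_k,y_k)$ we have
$$D_k=\begin{pmatrix}0&1&1\\ 1&0&0\\ 1&0&0\end{pmatrix}\quad\text{and}\quad T_k=\begin{pmatrix}0&0&0\\ 1&0&0\\ 1&0&0\end{pmatrix}.$$

Whenever $V(x_k)=V(y_k)$, the function $\delta_{x_k}-\delta_{y_k}$ is an eigenfunction with this common value as its eigenvalue.
So unique continuation fails, and $0$ and $1$ are almost surely eigenvalues of infinite multiplicity.
Each is an eigenvalue of $H_J$ with probability at least $1-(3/4)^{|J|}$, which rules out a Wegner estimate at these energies.

A single layer is a collar when $\det(D_k+V_k-E)\neq0$, and then
$$t(E)=\frac{V(x_k)+V(y_k)-2E}{\det(D_k+V_k-E)}\,T_k.$$
Its rank is generically $1$.
If $V(x_k)\neq V(y_k)$ and $E=1/2$, the determinant is $\pm1/8$ while the numerator vanishes, because the contributions of the two paths through the diamond cancel.
Thus $1/2\in\mc E_0$, and $r=0$ at this energy.

By Theorem \ref{T:main} the spectrum of $H$ is almost surely pure point with a basis of exponentially decaying eigenfunctions.
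The same is true after deleting an arbitrary deterministic set of edges, or adding an arbitrary deterministic set of edges between vertices at bounded distance.

\begin{thebibliography}{99}
\bibitem{AW} M. Aizenman and S. Warzel, \emph{Random Operators}, Grad. Stud. Math. 168, Amer. Math. Soc., 2015.
\bibitem{CKM} R. Carmona, A. Klein, and F. Martinelli, Anderson localization for Bernoulli and other singular potentials, \emph{Comm. Math. Phys.} 108 (1987).
\bibitem{CS} J. Chapman and G. Stolz, Localization for random block operators related to the XY spin chain, \emph{Ann. Henri Poincar\'e} 16 (2015).
\bibitem{DLS} F. Delyon, Y. L\'evy, and B. Souillard, Anderson localization for one- and quasi-one-dimensional systems, \emph{J. Stat. Phys.} 41 (1985).
\bibitem{DK} H. von Dreifus and A. Klein, A new proof of localization in the Anderson tight binding model, \emph{Comm. Math. Phys.} 124 (1989).
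\bibitem{Fu} H. Furstenberg, Noncommuting random products, \emph{Trans. Amer. Math. Soc.} 108 (1963).
\bibitem{Go} I. Ya. Goldsheid, Structure of the spectrum of the Schr\"odinger random difference operator, \emph{Dokl. Akad. Nauk SSSR} 255 (1980).
\bibitem{GM} I. Ya. Goldsheid and G. A. Margulis, Lyapunov exponents of a product of random matrices, \emph{Russian Math. Surveys} 44 (1989).
\bibitem{GK} A. Gorodetski and V. Kleptsyn, Non-stationary Anderson localization, preprint, 2024.
\bibitem{Gou} S. Gou\"ezel, Exponential bounds for random walks on hyperbolic spaces without moment conditions, \emph{Tunis. J. Math.} 4 (2022).
\bibitem{KLS} A. Klein, J. Lacroix, and A. Speis, Localization for the Anderson model on a strip with singular potentials, \emph{J. Funct. Anal.} 94 (1990).
\bibitem{KS} H. Kunz and B. Souillard, Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires, \emph{Comm. Math. Phys.} 78 (1980).
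\bibitem{La} J. Lacroix, Localisation pour l'op\'erateur de Schr\"odinger al\'eatoire dans un ruban, \emph{Ann. Inst. H. Poincar\'e Sect. A} 40 (1984).
\bibitem{MS} D. Macera and S. Sodin, Anderson localisation for quasi-one-dimensional random operators, \emph{Ann. Henri Poincar\'e} 23 (2022).
\bibitem{Ra} N. Rangamani, Singular-unbounded random Jacobi matrices, \emph{J. Math. Phys.} 60 (2019).
\bibitem{RW} S. Redolfi and R. Weikard, Green's functions for first-order systems of ordinary differential equations without the unique continuation property, \emph{Integral Equations Operator Theory} 94 (2022).
\end{thebibliography}

\end{document}
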